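\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=(\alph*),topsep=2pt,itemsep=2pt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator*{\avg}{avg}

\title{Quantized Acceleration Is Optimal:\\ The Bit Complexity of Distributed Smooth Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

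\begin{document}
\maketitle

\begin{abstract}
Compressing gradients creates multiplicative noise, and accelerated methods slow down in proportion to this noise. We show that the resulting communication cost cannot be avoided by any algorithm. Suppose that $m$ machines hold convex functions on $\R^d$ whose sum has condition number $\kappa$. We prove that every randomized protocol that finds the minimizer to accuracy $\epsilon$ exchanges $\Omega(md\sqrt{\kappa}\log(1/\epsilon))$ bits with the coordinator, provided that $d$ exceeds a fixed polynomial in $m$, $\kappa$, and $\log(1/\epsilon)$. The bound holds for least squares. It places no restriction on the content of the messages, on their lengths, or on the number of rounds. A quantized accelerated method matches it up to an absolute constant. To our knowledge, this is the first lower bound for unrestricted protocols that grows polynomially with $\kappa$. Without strong convexity, we obtain the tight bound $\Theta(md\sqrt{L/\epsilon})$.
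\end{abstract}

\section{Introduction}\label{sec:1}

We study the distributed problem
\begin{equation}\label{eq:problem}
\min_{x\in\R^d} f(x)=\sum_{i=1}^m f_i(x),
\end{equation}
where the convex function $f_i$ is known only to machine $i$. The sum $f$ is $L$-smooth and $\mu$-strongly convex. We write $\kappa=L/\mu$ for its condition number and $x_\star$ for its minimizer.

When exact gradients can be exchanged, Nesterov's method reaches accuracy $\epsilon$ in $O(\sqrt\kappa\log(1/\epsilon))$ iterations, and no gradient method is faster in high dimension \cite{Nesterov}. The situation is less clear when the cost is measured in bits. A machine may send a few coordinates, a random sketch, or information that has nothing to do with a gradient. Since the work of Tsitsiklis and Luo \cite{TL}, the basic lower bound for such general protocols has been of order $d\log(1/\epsilon)$ per machine. This is just the length of the answer, and it does not depend on $\kappa$. The question that we address is the following:

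\smallskip
\emph{Can any protocol solve \eqref{eq:problem} with fewer bits than an accelerated gradient method with quantized gradients?}
\smallskip

\noindent We show that the answer is no, up to an absolute constant. We begin with the connection to multiplicative noise, which explains why one might have hoped for the opposite answer.

\subsection{Motivation}

A stochastic gradient $g$ satisfies the \emph{growth condition} if it is unbiased and
\begin{equation}\label{eq:growth}
\E\|g(x)-\nabla f(x)\|^2\le\delta\|\nabla f(x)\|^2+\sigma^2 .
\end{equation}
Chen, Na, and Kolar \cite{CNK} proved that accelerated dual averaging contracts at the rate $1-1/((1+\delta)\sqrt\kappa)$, up to a floor proportional to $\sigma^2$, for every $\delta\ge0$. See also \cite{VBS}.

Compression is a standard source of such noise. If only $s$ random coordinates of the gradient are transmitted, and these are rescaled by $d/s$, then \eqref{eq:growth} holds with $1+\delta=d/s$ and $\sigma=0$. The number of coordinates sent by each machine is then of order
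\begin{equation}\label{eq:product}
s\cdot(1+\delta)\sqrt\kappa\log(1/\epsilon)=d\sqrt\kappa\log(1/\epsilon),
\end{equation}
whatever the value of $s$. Thus, compression saves nothing at this rate. A milder dependence on $\delta$, a better compressor, or an entirely different kind of message could in principle reduce \eqref{eq:product}. A lower bound for a particular oracle cannot exclude all of these options, because the designer of a protocol also chooses the oracle.

\subsection{Communication model}

We work in the standard coordinator model.

\begin{definition}[Protocol]\label{def:protocol}
Each machine has a private channel to a coordinator, who has no input. All parties share a random string. At each step the coordinator selects a channel and a direction, and one bit is sent. The choices, bits, and final output $\hat x$ of the coordinator are measurable functions of the \emph{transcript}, that is, of all bits sent so far. A bit sent by machine $i$ is a measurable function of $f_i$ and of the history of its own channel. The \emph{cost} is the worst-case total number of bits.
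\end{definition}

Let $\mathcal F(\mu,L)$ be the class of tuples $(f_1,\dots,f_m)$ of differentiable convex functions such that $f$ is $L$-smooth and $\mu$-strongly convex, $\|x_\star\|\le1$, and $\sum_i\|\nabla f_i(0)\|^2\le L^2$. A protocol has \emph{accuracy} $\epsilon$ on an instance if $\|\hat x-x_\star\|\le\epsilon$ with probability at least $2/3$.

\begin{theorem}\label{thm:main}
There are absolute constants $c_0,C_0,\kappa_0,\epsilon_0>0$ with the following property. Suppose that $m\ge2$, $\kappa\ge\kappa_0$, $0<\epsilon\le\epsilon_0$, and
\begin{equation}\label{eq:dim}
d\ge C_0\,m^3\kappa^2\log^3(m\kappa/\epsilon).
\end{equation}
\begin{enumerate}
\item Every protocol that has accuracy $\epsilon$ on all least-squares instances in $\mathcal F(\mu,L)$ costs at least $c_0\,md\sqrt\kappa\log(1/\epsilon)$ bits.
\item Some protocol has accuracy $\epsilon$ on all of $\mathcal F(\mu,L)$ and costs at most $C_0\,md\sqrt\kappa\log(1/\epsilon)$ bits.
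\end{enumerate}
\end{theorem}

In particular, a method that exchanges $s$ bits per machine and iteration needs $\Omega((d/s)\sqrt\kappa\log(1/\epsilon))$ iterations, for every $s\ge1$.

\subsection{Contribution and related work}

Our contribution is Theorem~\ref{thm:main}(a). Earlier lower bounds fall into two groups.

The first group allows arbitrary messages. Tsitsiklis and Luo \cite{TL} proved the bound $\Omega(d\log(1/\epsilon))$ for two processors. Korhonen and Alistarh \cite{KA} obtained an additional factor $m$ in the coordinator model. Neither bound grows with $\kappa$. The bounds of \cite{VWW,Ghadiri} for linear systems and regression are stated in terms of the dimension, the number of machines, and the input precision. The quadratic bound of \cite{DKS} for finding an approximate null vector concerns one-way communication, and \cite{SSV} studies memory in place of communication.

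The second group obtains the factor $\sqrt\kappa$ by restricting the algorithm. The round lower bounds of \cite{AS,Scaman} assume that iterates lie in a span generated by local computations. The bounds of \cite{HHY} for compressed methods make a similar assumption and use a worst-case compressor. The bounds of \cite{SER,BHSW,DEM,Shamir} apply to randomized algorithms that access a matrix through matrix-vector products. None of these results limits a machine that sends arbitrary functions of its data. Moreover, a lower bound on rounds says little about bits, since a round may carry a single bit.

Part (b) uses known ideas and is included because the proof of (a) needs it in a precise form. It combines stochastic quantization \cite{QSGD}, compression of gradient differences \cite{DIANA}, and accelerated dual averaging with optimistic steps \cite{Joulani}. Accelerated compressed methods with comparable rates appear in \cite{ADIANA,CANITA}.

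The proof of (a) has three steps. Each machine holds a random subspace, and the subspaces intersect in a hidden line.
\begin{enumerate}[label=(\roman*)]
\item One round of communication improves the best available estimate of the line by a factor of only $1+O(1/\sqrt\kappa)$, even if its messages are long.
\item One more gradient step therefore cannot help much, so the error of the best estimate must be nearly a null vector of the Hessian. The error of most machines is nearly as small as the best one, and it has the same property.
\item The successive corrections of such a machine are orthogonal, and they are nearly null vectors for the data of the \emph{other} machines. There are $\Omega(\sqrt\kappa\log(1/\epsilon))$ corrections, and learning each of them costs $\Omega(d)$ bits.
\end{enumerate}
Steps (ii) and (iii) convert a statement about rounds into a statement about bits. In step (i), we borrow the nearly square Gaussian instance from \cite{BHSW} and the idea of a likelihood-ratio recursion from \cite{SER}. The device of taking a high power and applying the Blaschke--Petkantschin formula goes back to \cite{BS,Grinberg}.

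\subsection{Structure of the paper}

Section~\ref{sec:2} collects preliminaries and presents the quantized accelerated method. Section~\ref{sec:3} constructs the hard instance and bounds the progress of a round. Section~\ref{sec:4} proves the lower bound. Section~\ref{sec:5} derives consequences, and Section~\ref{sec:6} concludes.

\section{Preliminaries}\label{sec:2}

We write $\|\cdot\|$ for the Euclidean or operator norm, $P_V$ for the orthogonal projector onto $V$, and $a_+=\max(a,0)$. Logarithms are natural, and $C$ denotes an absolute constant that may change between occurrences. A ball of radius $r$ in $\R^p$ has an $\eta$-net with at most $(1+2r/\eta)^p$ points. All selections of nets and minimizers are made measurably.

The first lemma lists standard facts. See \cite{DS} for (a), \cite[Proposition A.3]{HMT} for (b), and \cite[Chapter 3]{Muirhead} for (c).

\begin{lemma}\label{lem:gauss}
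Let $G$ be a $p\times q$ standard Gaussian matrix with $p\ge q$.
\begin{enumerate}
\item $\E\sigma_{\min}(G)\ge\sqrt p-\sqrt q$ and $\E\|G\|\le\sqrt p+\sqrt q$. If $F$ is $1$-Lipschitz for the Frobenius norm, then $\PP(F(G)\le\E F(G)-t)\le e^{-t^2/2}$.
\item If $q\ge2$, then $\PP(\sigma_{\min}(G)\le t)\le\big(e\sqrt p\,t/(p-q+1)\big)^{p-q+1}$.
\item For a fixed unit vector $h$, the variable $1/(h^\top(G^\top G)^{-1}h)$ has the law $\chi^2_{p-q+1}$.
\end{enumerate}
\end{lemma}

Let $\omega$ be the uniform law on the unit sphere of $\R^d$, and $\omega_K$ the uniform law on the unit sphere of a subspace $K$. Let $\nu$ be the uniform law on $k$-dimensional subspaces, and $\nu_u$ the uniform law on those that contain $u$. We write $\vol(u_1,\dots,u_j)=\prod_{l\le j}\dist(u_l,\spn(u_1,\dots,u_{l-1}))$.

\begin{lemma}\label{lem:geom}
The following statements hold.
\begin{enumerate}
\item $\omega(du)\,\nu_u(dK)=\nu(dK)\,\omega_K(du)$.
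\item For $j\le k$ and $\phi\ge0$,
\[
\int\!\!\int\vol(u_1,\dots,u_j)^{d-k}\prod_{l\le j}\phi(u_l)\,d\omega_K^{\otimes j}\,\nu(dK)\le\Big(\int\phi\,d\omega\Big)^j .
\]
\item If $V\subset K$ has even dimension $J$ with $2\le J<k$, then $\int\dist(u,V)^{-(k-J-1)}\omega_K(du)\le k^{J/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of (a) are the rotation-invariant law on pairs $u\in K$.

For (b), a rotation-invariant law on tuples is determined by the law of their Gram matrix. For $j$ independent uniform unit vectors in $\R^p$ with $p\ge j$, this matrix has density proportional to $\vol^{p-j-1}$ \cite[Section 5.1]{Muirhead}. We compare $p=k$ with $p=d$. Weighting the law $\int\omega_K^{\otimes j}\nu(dK)$ by $\vol^{d-k}$ then gives a multiple of $\omega^{\otimes j}$. The multiple is at most one because $\vol\le1$.

For (c), $\dist(u,V)^2$ has the law $\mathrm{Beta}(a,J/2)$ with $a=(k-J)/2$. Its moment of order $1/2-a$ equals $\prod_{l=0}^{J/2-1}\frac{a+l}{1/2+l}\le(2a)^{J/2}$.
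\end{proof}

\subsection{Acceleration under quantization noise}

Fix $\rho>0$. Given $v\in\R^d$, let $\iota\ge0$ be the least integer with $\|v\|\le2^\iota\rho$. We obtain $Q(v)$ by rounding each coordinate, independently and without bias, to an adjacent multiple of $2^\iota\rho/(8\sqrt d)$. Then
\begin{equation}\label{eq:Q}
\E Q(v)=v,\qquad\E\|Q(v)-v\|^2\le4^\iota\rho^2/256\le\|v\|^2/64+\rho^2,
\end{equation}
which has the form \eqref{eq:growth}. The vector $Q(v)$ is specified by $\iota$ and an integer vector of norm at most $9\sqrt d$. There are at most $C^d$ such vectors. Hence $Q(v)$ fits in a message of fixed length $Cd$ unless $\iota>d$, an event that we call an \emph{overflow}.

The method starts from a point $p$ known to all parties and from vectors $h_{i,0}$ shared by machine $i$ and the coordinator. Put $x_0=p$ and $g_0=0$. For $t=1,\dots,R$, let
\begin{subequations}\label{eq:scheme}
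\begin{align}
z_t&=p-\frac1{88L}\Big(\sum_{l<t}l\,g_l+t\,g_{t-1}\Big),\qquad x_t=\frac{t-1}{t+1}x_{t-1}+\frac2{t+1}z_t,\\
h_{i,t}&=h_{i,t-1}+Q\big(\nabla f_i(x_t)-h_{i,t-1}\big),\\
g_t&=g_{t-1}+Q\Big(\sum_ih_{i,t}-g_{t-1}\Big).
\end{align}
\end{subequations}
The machines send the quantized vectors in the second line, and the coordinator sends the one in the third line to every machine. In the actual protocol an overflowing message is replaced by zero, so the protocol agrees with \eqref{eq:scheme} when no overflow occurs.

\begin{proposition}\label{prop:upper}
Let the $f_i$ be convex, and let $f$ be $L$-smooth with a minimizer $x_\star$. Suppose that $\E\|p-x_\star\|^2\le r^2$ and $\sum_i\E\|h_{i,0}-\nabla f_i(p)\|^2\le L^2r^2$. Set $\rho^2=L^2r^2/(mR^3)$. Then \eqref{eq:scheme} satisfies
\[
\E f(x_R)-f(x_\star)\le\frac{90Lr^2}{R^2},\qquad\sum_i\E\|h_{i,R}-\nabla f_i(x_R)\|^2\le\frac{729L^2r^2}{R^2},
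\]
and the probability of an overflow is at most $CmR^34^{-d}$.
\end{proposition}

\begin{proof}
See Appendix~\ref{app:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
The hypotheses of Proposition~\ref{prop:upper} hold with $p=0$, $h_{i,0}=0$, and $r=1$. If $R=\lceil54\sqrt\kappa\rceil$, then by strong convexity they hold again for $x_R$ and $h_{i,R}$ with $r/2$ in place of $r$. After $\lceil\log_2(2/\epsilon)\rceil$ restarts, the mean squared error is at most $\epsilon^2/4$. Markov's inequality gives failure probability at most $1/4$. By \eqref{eq:dim}, overflows add at most $1/12$.
\end{proof}

\section{The Progress of a Round}\label{sec:3}

We now construct the hard instance and carry out step (i). From here on, \eqref{eq:dim} holds and $\kappa_0$ and $C_0$ are sufficiently large. By scaling, we may take $L=226$.

\subsection{The hard instance}

Define
\[
n=\Big\lceil\Big(1+\frac{202}{\sqrt\kappa}\Big)\frac dm\Big\rceil,\quad N=mn,\quad k=d-n,\quad b=N-d,\quad\gamma=\frac bd,\quad\tau=\frac bm .
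\]
Then $202/\sqrt\kappa\le\gamma\le404/\sqrt\kappa\le1/100$, $k\ge0.49d$, and $N-n\ge d/2$.

Draw $u$ from $\omega$ conditioned on $\sqrt\gamma\le u_1\le2\sqrt\gamma$, and let $\pi(u)$ be its density with respect to $\omega$. Given $u$, let $A_1,\dots,A_m\in\R^{n\times d}$ have independent rows with law $\mathcal N(0,I-uu^\top)$. Stack them into $W\in\R^{N\times d}$. The subspaces $K_i=\ker A_i$ are then independent given $u$, each with law $\nu_u$. Machine $i$ receives $K_i$, or equivalently
\begin{equation}\label{eq:instance}
f_i(x)=\frac12\dist(x,K_i)^2+\frac1{2m}(x_1-\sqrt\gamma)^2 .
\end{equation}
Every $f_i$ is minimized at $x_\star=(\sqrt\gamma/u_1)\,u$, and $1/2\le\|x_\star\|\le1$. Put $H=\sum_i(I-P_{K_i})$, so that $Hu=0$.

\begin{lemma}\label{lem:instance}
The following statements hold.
\begin{enumerate}
\item $\pi\le e^b$.
\item There is an event $\cG$ of probability at least $0.9$ on which
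\[
W^\top W/(9d)\preceq H\preceq225I,\qquad\nabla^2f\succeq(\gamma^2/180)I .
\]
On $\cG$, the instance belongs to $\mathcal F(\mu,L)$.
\item If instead $K_1,\dots,K_m$ are independent with law $\nu$, then for every $\Lambda\ge0$,
\[
\PP\big(\sigma_{\min}(H)\le(\gamma e^{-\Lambda}/9)^2\big)\le2e^{-b\Lambda}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix~\ref{app:instance}.
\end{proof}

\subsection{Two moment inequalities}

In this section, protocols are deterministic and are defined for all tuples $(K_1,\dots,K_m)$. We also allow a machine to see the entire transcript. The inputs that produce a given transcript form a product set $\cA_1\times\dots\times\cA_m$, where $\cA_i$ consists of the inputs consistent with the messages of machine $i$ \cite{KN}. A \emph{view} of machine $i$ is any function of the transcript that determines $\cA_i$. The transcript itself is always a view.

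We measure the precision of a subspace $V$ and the information released by machine $i$ by
\[
\lambda(V)=\log\frac1{\dist(u,V)},\qquad\alpha_i=\frac1n\log\frac{\nu_u(\cA_i)}{\nu(\cA_i)} .
\]
Transcripts with some $\nu(\cA_i)=0$ have probability zero and are ignored.

A transcript is \emph{$\Lambda$-certified} if $\sigma_{\min}(H)\le(\gamma e^{-\Lambda}/9)^2$ for every tuple in its product set. By convention, every transcript is $0$-certified. A certified transcript stays certified when it is extended.

Fix positive integers $M$ and $j\le J$, with $J$ even, and a level $\Lambda\ge0$ such that
\begin{equation}\label{eq:sizes}
b+M+1\le j\tau,\qquad(J+1)(\Lambda+\log d)\le b .
\end{equation}
All protocols below send at most $M$ bits. The first lemma shows that a machine can release only as much information as it can turn into an estimate of its own.

\begin{lemma}\label{lem:release}
Let $Z$ be a view of machine $i$. There is a $j$-dimensional subspace $V_i\subset K_i$, depending only on $Z$ and $K_i$, such that with probability at least $1-e^{-5\tau}$,
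\[
\alpha_i\le\lambda(V_i)+6\gamma .
\]
\end{lemma}

\begin{proof}
Fix a value $z$ of $Z$ that has positive probability, and let $\cA$ be the corresponding set $\cA_i$. The inputs are independent given $u$, and transcripts correspond to product sets. Hence
\[
\PP(Z=z\mid u,K_i)=\mathbf 1_{\cA}(K_i)\,\psi(u)
\]
for some function $0\le\psi\le1$. Put $\phi(u)=\pi(u)\psi(u)\nu_u(\cA)/\nu(\cA)$. Then
\begin{equation}\label{eq:phi}
\int\phi\,d\omega=\frac{\PP(Z=z)}{\nu(\cA)},\qquad\PP(Z=z)\le e^b\nu(\cA),
\end{equation}
where the inequality uses Lemmas~\ref{lem:instance}(a) and~\ref{lem:geom}(a). Define
\[
\Theta(K)=\min_{V\subset K,\ \dim V=j}\int\phi(u)\dist(u,V)^n\,\omega_K(du),
\]
and let $V_i$ be a minimizer for $K=K_i$. By Lemma~\ref{lem:geom}(a),
\[
\E\big[\mathbf 1_{Z=z}\,e^{n(\alpha_i-\lambda(V_i))}\big]=\int_{\cA}\Theta\,d\nu .
\]

Consider the inner integral in Lemma~\ref{lem:geom}(b), where $d-k=n$. Integrate $u_j,u_{j-1},\dots,u_1$ in this order. Each integration contributes at least $\Theta(K)$, because the preceding vectors span a subspace of $K$ of dimension less than $j$. Therefore $\int\Theta^jd\nu\le(\int\phi\,d\omega)^j$. H\"older's inequality and \eqref{eq:phi} give
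\[
\int_{\cA}\Theta\,d\nu\le\nu(\cA)^{1-1/j}\,\frac{\PP(Z=z)}{\nu(\cA)}\le e^{b/j}\,\PP(Z=z)^{1-1/j}.
\]
The view takes at most $2^{M+1}$ values. Summing over them and using concavity and \eqref{eq:sizes}, we obtain
\[
\E\,e^{n(\alpha_i-\lambda(V_i))}\le(e^b2^{M+1})^{1/j}\le e^\tau .
\]
Markov's inequality completes the proof, since $6\tau/n=6b/N\le6\gamma$.
\end{proof}

The second lemma goes in the opposite direction. It bounds every estimate of a machine by the information that the other machines have released. Let $\varrho=(N-n)/(k-J-1)$. Since $N-n=k+b$ and $k-J-1\ge0.48d$, we have $1\le\varrho\le1+5\gamma$.

\begin{lemma}\label{lem:estimate}
Let $V$ be a subspace of dimension at most $J$ that depends only on $K_i$ and the transcript. Outside an event of probability at most $e^{-5\tau}$, if the transcript is $\Lambda$-certified, then
\[
\lambda(V)-\Lambda\le\varrho\Big(\avg_{i'\ne i}\alpha_{i'}-\Lambda\Big)+13\gamma .
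\]
\end{lemma}

\begin{proof}
Since $u\in K_i$, projecting $V$ onto $K_i$ does not decrease $\lambda(V)$. Neither does enlarging it. We may thus assume that $V\subset K_i$ and $\dim V=J$. Let
\[
X=\exp\Big((k-J-1)\lambda(V)-n\sum_{i'\ne i}\alpha_{i'}\Big).
\]
On a fixed transcript, the factor $e^{-n\alpha_{i'}}$ replaces the probability $\nu_u(\cA_{i'})$ by $\nu(\cA_{i'})$. By Lemmas~\ref{lem:instance}(a) and~\ref{lem:geom}(a),(c), the transcript contributes to $\E X$ at most
\[
e^b\prod_{i'\ne i}\nu(\cA_{i'})\int_{\cA_i}\int\dist(u,V)^{-(k-J-1)}\omega_K(du)\,\nu(dK)\le e^bk^{J/2}\prod_{i'=1}^m\nu(\cA_{i'}).
\]
The product sets are disjoint. By Lemma~\ref{lem:instance}(c), the $\Lambda$-certified ones have total $\nu^{\otimes m}$-measure at most $2e^{-b\Lambda}$. Hence $\E[X\mathbf 1_{\rm certified}]\le e^{2b-b\Lambda}$ by \eqref{eq:sizes}. Outside an event of probability $e^{-5\tau}$, a certified transcript therefore satisfies
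\[
(k-J-1)\lambda(V)\le n\sum_{i'\ne i}\alpha_{i'}-b\Lambda+2b+5\tau .
\]
Subtract $(k-J-1)\Lambda$ from both sides and use $k+b=(m-1)n$ to get
\[
(k-J-1)(\lambda(V)-\Lambda)\le n\sum_{i'\ne i}(\alpha_{i'}-\Lambda)+(J+1)\Lambda+2b+5\tau .
\]
The last three terms sum to at most $6b$. Dividing by $k-J-1\ge0.48d$ proves the claim.
\end{proof}

\subsection{Combining the inequalities}

In a \emph{round}, the coordinator first sends arbitrary messages, and then all machines send messages simultaneously. Messages may be empty, so one step of Definition~\ref{def:protocol} is also a round.

\begin{proposition}\label{prop:round}
Let $\cP$ be a protocol with a chosen view for each machine. Let $V_1,\dots,V_m$ be the subspaces of Lemma~\ref{lem:release}, and put $\ell=\max_i\lambda(V_i)$. Let $\cP'$ continue $\cP$ for at most two rounds. Let $V$ be a subspace of dimension at most $J$ that a fixed machine computes from its input and the transcript of $\cP'$. Outside an event of probability at most $7me^{-5\tau}$, if the transcript of $\cP$ is $\Lambda$-certified, then
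\begin{enumerate}
\item $\lambda(V)\le\ell+70\gamma\,(1+(\ell-\Lambda)_+)$;
\item $\avg_i(\ell-\lambda(V_i))\le70\gamma\,(1+(\ell-\Lambda)_+)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We exclude the exceptional events of the at most $6m+1$ applications of Lemmas~\ref{lem:release} and~\ref{lem:estimate} made below. Let $\theta=\max_i\alpha_i-\Lambda$. At the end of $\cP$, Lemma~\ref{lem:release} gives $\theta\le\ell-\Lambda+6\gamma$.

Consider one more round, and fix $i$. Form the protocol in which only machine $i$ sends its message of this round. In this protocol, $\alpha_i$ has its new value and every other $\alpha_{i'}$ has its old value. Apply Lemma~\ref{lem:release} with the whole transcript as the view, and apply Lemma~\ref{lem:estimate} to the resulting subspace. The new value of $\alpha_i-\Lambda$ is then at most $\varrho\theta+19\gamma$. Thus a round replaces $\theta$ by at most $\varrho\theta+19\gamma$.

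After two rounds, possibly empty, Lemma~\ref{lem:estimate} yields
\[
\lambda(V)-\Lambda\le\varrho^3(\ell-\Lambda+6\gamma)+19\gamma(\varrho^2+\varrho)+13\gamma .
\]
This proves (a), since $1\le\varrho^3\le1+16\gamma$ and $\varrho\le1.05$.

For (b), apply Lemma~\ref{lem:estimate} to each $V_i$ in $\cP$. Take $i$ with $\lambda(V_i)=\ell$, and let $y=\avg_{i'\ne i}(\ell-\lambda(V_{i'}))\ge0$. Together with Lemma~\ref{lem:release}, this gives
\[
\ell-\Lambda\le\varrho(\ell-y-\Lambda+6\gamma)+13\gamma .
\]
Hence $y\le5\gamma(\ell-\Lambda)_++20\gamma$.
\end{proof}

Part (a) shows that a round gains only $O(\gamma)$ in precision, provided that $\ell-\Lambda$ is bounded. Part (b) shows that most machines know almost as much as the best one, even if their views contain only their own channels. Both statements weaken when $\ell$ moves far beyond $\Lambda$. We handle this in the next section by renewing the certificate at a small cost.

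\section{From Rounds to Bits}\label{sec:4}

This section proves Theorem~\ref{thm:main}(a). Let $D=2\cdot10^6$, and let $c\in(0,10^{-3})$ be a small absolute constant, to be fixed at \eqref{eq:polishcost}. Define
\begin{gather*}
\Gamma=\log(10^6/c),\qquad R=\lceil c/\gamma\rceil,\qquad\beta=280\gamma\Gamma,\qquad r_s=e^{-s\Gamma},\qquad\eta=\gamma\epsilon/m,\\
S=\Big\lfloor\frac{\log(1/(2\epsilon))}{\Gamma}\Big\rfloor-1,\qquad T=\Big\lfloor\frac{S\Gamma}{D\beta}\Big\rfloor=\Big\lfloor\frac S{280D\gamma}\Big\rfloor .
\end{gather*}
We take $\epsilon_0=e^{-2\Gamma}/2$, so that $S\ge1$ and $S\ge\log(1/\epsilon)/(4\Gamma)$. We take $\kappa_0$ so large that
\begin{equation}\label{eq:small}
\gamma\le\frac c{1+\Gamma},\qquad2D\beta\le1,\qquad T\ge\max\Big\{10^4,\ \frac S{560D\gamma}\Big\},\qquad(R+3)\beta<\Gamma .
\end{equation}
The last inequality follows from the first, since $(R+3)\beta\le280(c+4\gamma)\Gamma$. Note that $T$ is at least a constant multiple of $\sqrt\kappa\log(1/\epsilon)$. Note also that the error terms in Proposition~\ref{prop:round} are at most $\beta$ whenever $\ell\le\Lambda+3\Gamma$.

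Suppose, for a contradiction, that a protocol with accuracy $\epsilon$ costs at most $mdT/12000$ bits. We call it the \emph{original protocol}. Extend it arbitrarily to all inputs of the form \eqref{eq:instance}, within the same budget. By averaging, we can fix its random string so that
\begin{equation}\label{eq:correct}
\PP\big(\cG\text{ holds and }\|\hat x-x_\star\|\le\epsilon\big)\ge0.6 .
\end{equation}

Put $\zeta=\log(m\kappa/\epsilon)$, so that $S\le T\le\zeta/\gamma$. Every protocol built below sends at most $M=\lceil Cmd\zeta/\gamma\rceil$ bits. Let $j=\lceil(b+M+1)/\tau\rceil$ and $J=2Tj$. Then $J\le Cm^2\zeta^2/\gamma^3$. Since $\tau=\gamma d/m$, condition \eqref{eq:dim} gives
\begin{equation}\label{eq:budget}
C'J(\zeta+\log d)\le\tau
\end{equation}
for any prescribed absolute constant $C'$, once $C_0$ is large enough. Indeed, $d/(\zeta+\log d)$ increases with $d$, and $\log d\le\log C_0+6\zeta$ when \eqref{eq:dim} is an equality. In particular, \eqref{eq:sizes} holds for all $\Lambda\le S\Gamma$.

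\subsection{Renewing the certificate}

We insert up to $S-1$ \emph{polishing steps} into the original protocol. They do not affect its messages. Polishing step $s$ is specified by a machine $i$ and by the index of a point $z'$ in an $\eta$-net of the unit ball of the current subspace $V_i$. It proceeds as follows, with $p_0=0$.
\begin{enumerate}[label=\arabic*.]
\item Machine $i$ sends the point $p_s$ nearest to $z'$ in a fixed $r_s$-net of the ball with center $p_{s-1}$ and radius $4r_{s-1}$. The coordinator forwards it to all machines.
\item The parties run $R$ iterations of \eqref{eq:scheme} from $p_s$, with $r=3r_s$, zero initial vectors $h_{\cdot,0}$, and a fresh random string. Let $q$ be the result.
\item Each machine reports $\dist(q,K_{i'})^2$ for its own subspace $K_{i'}$, rounded up to a multiple of $10^{-6}\gamma^2r_{s-1}^2/m$. It sends a failure symbol if the multiplier exceeds $3m$.
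\end{enumerate}
The step takes $R+2$ rounds. Its messages have fixed lengths, which total at most $C_1d(R+\Gamma)$ bits on each channel. The absolute constant $C_1$ does not depend on $c$. By \eqref{eq:small}, all polishing steps together place at most
\begin{equation}\label{eq:polishcost}
C_1Sd(R+\Gamma)\le1120\,C_1Dc\cdot dT\le dT/6000
\end{equation}
bits on each channel, where the last inequality fixes $c$.

\begin{lemma}\label{lem:polish}
Suppose that $\cG$ holds and $\|p_s-x_\star\|\le3r_s$. With probability at least $1/2$ over the fresh random string, the transcript after polishing step $s$ is $(s-1)\Gamma$-certified.
\end{lemma}

\begin{proof}
All $\nabla f_i(x_\star)$ vanish. By \eqref{eq:coco}, $\sum_i\|\nabla f_i(p_s)\|^2\le L^2\|p_s-x_\star\|^2$, so Proposition~\ref{prop:upper} applies. By Markov's inequality and the overflow bound, with probability at least $1/2$,
\[
f(q)\le\frac{4\cdot90\cdot226\cdot9\,r_s^2}{R^2}\le\frac{10^6\gamma^2r_s^2}{c^2}=10^{-6}\gamma^2r_{s-1}^2 .
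\]
Strong convexity then gives $\|q-x_\star\|^2\le3.6\cdot10^{-4}$, so $\|q\|\ge0.4$. No machine reports a failure, and the reports sum to at most $3\cdot10^{-6}\gamma^2r_{s-1}^2$. Every tuple in the product set yields the same $q$ and the same reports. For each such tuple, $q^\top Hq/\|q\|^2\le(\gamma r_{s-1}/9)^2$.
\end{proof}

\subsection{Schedules and tests}

We will choose the polishing steps with knowledge of $u$. To justify this, we apply Proposition~\ref{prop:round} to all possible choices at once.

Fix the fresh random strings. A \emph{schedule} consists of a number $t\le M$ of rounds, together with the starting round, machine, and net index of each polishing step begun within these rounds. It defines a deterministic protocol, which stops after $t$ rounds.

As the view of machine $i$ we take the list of bits on its own channel. Each bit is tagged with its direction and with whether it belongs to a polishing step. This list determines $\cA_i$, and there are at most $8^{x+1}$ lists of length at most $x$. Lemma~\ref{lem:release} assigns subspaces $V_i$ to the schedule. The definition is not circular, because a polishing step uses $V_i$ for the schedule truncated just before that step.

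A \emph{test} is a two-round continuation of a schedule, used only in the analysis. It is specified by a machine $i$, at most $T$ round numbers, and a net index. Let $U$ be the sum of the subspaces $V_i$ at these rounds. The index selects a point in an $\eta$-net of the unit ball of $U$. Machine $i$ sends the nearest point $\tilde z$ in a fixed $\eta$-net of the unit ball of $\R^d$. The coordinator forwards $\tilde z$, and every machine $i'$ returns $(I-P_{K_{i'}})\tilde z$ to within $\eta$. The result of the test is
\[
z^+=\tilde z-\frac1{225}\,(\text{sum of the replies}).
\]

The number of schedules, tests, and lists of $O(T)$ round numbers or lengths is at most
\[
\exp\big(CJ\log(3/\eta)+CT\log(mM)\big)\le e^{\tau},
\]
by \eqref{eq:budget}. Apply Proposition~\ref{prop:round} to every schedule and every $\Lambda\in\{0,\Gamma,\dots,S\Gamma\}$, with the following choices of $V$:
\begin{enumerate}[label=(\roman*)]
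\item each subspace $V_i$ of a schedule that is one round longer;
\item $\spn(\hat x)$, if the original protocol has ended, and $\{0\}$ otherwise;
\item $\spn(z^+)$, for each test.
\end{enumerate}
Also apply Lemma~\ref{lem:estimate} to the empty schedule, where all $\alpha_i=0$, which gives $\ell\le13\gamma$. Let $\mathcal E_1$ be the event that all these conclusions hold. A union bound and \eqref{eq:budget} give $\PP(\mathcal E_1^c)\le e^{-3\tau}$.

We need one more event. It expresses that nearly null vectors for the data of the other machines are expensive to learn.

\begin{lemma}\label{lem:count}
Let $T'=\lceil T/3\rceil$. There is an event $\mathcal E_2$ with $\PP(\mathcal E_2^c)\le e^{-3\tau}$ on which the following holds for every schedule and every machine $i$. Let $U$ be the sum of the subspaces $V_i$ at any $T$ or fewer rounds. If $U$ contains orthonormal vectors $v_1,\dots,v_{T'}$ with $\|Wv_l\|^2\le0.09d$ for all $l$, then channel $i$ has carried more than $dT/3000$ bits.
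\end{lemma}

\begin{proof}
Let $B$ consist of the $N-n\ge d/2$ rows of $W$ outside $A_i$. Given $u$ and $K_i$, it is a standard Gaussian matrix on $u^\perp$.

First fix a subspace $U$ with $T'\le\dim U\le J\le d/25$. Let $F(B)=\min_E\|BE\|_F$, where $E$ ranges over matrices with $T'$ orthonormal columns in $U$. This function is $1$-Lipschitz. Since $\|P_{u^\perp}E\|_F^2\ge T'-1$, Lemma~\ref{lem:gauss}(a), applied to $B$ on $P_{u^\perp}U$, gives
\[
\E F(B)\ge\big(\sqrt{d/2}-\sqrt{d/25}\big)\sqrt{T'-1}\ge0.4\sqrt{dT'} .
\]
Therefore $\PP(F(B)\le0.3\sqrt{dT'})\le e^{-dT'/200}\le e^{-dT/600}$.

Now suppose that channel $i$ has carried at most $x=dT/3000$ bits. Given $K_i$, the subspace $U$ is determined by the schedule, the chosen rounds, the view of machine $i$, and the lengths of this view at those rounds. There are at most $e^\tau8^{x+1}$ possibilities. The total failure probability is at most $me^\tau8^{x+1}e^{-dT/600}\le e^{-3\tau}$.
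\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a)}

The proof has three steps.

\smallskip\noindent\underline{Step 1: the adaptive run.}
We choose a schedule one round at a time. Write $\ell_t$ for the value of $\ell=\max_i\lambda(V_i)$ after round $t$. We run the original protocol by default. Suppose that $s-1$ polishing steps have been completed, with $s\le S-1$. Then we begin step $s$ as soon as $\ell_t\ge s\Gamma$. We use a machine $i$ with $\lambda(V_i)=\ell_t$ and the net point $z'$ nearest to $P_{V_i}x_\star$. We stop when $\ell_t\ge S\Gamma$, or when the original protocol has ended and no polishing step is due or in progress.

With this choice, $\|z'-x_\star\|\le r_s+\eta\le2r_s$. By induction $\|p_{s-1}-x_\star\|\le3r_{s-1}$, so $z'$ lies within $4r_{s-1}$ of $p_{s-1}$. It follows that $\|p_s-x_\star\|\le3r_s$.

The starting round and the point $p_s$ do not depend on the random string of step $s$. Hence Lemma~\ref{lem:polish} and \eqref{eq:correct} show that, with probability at least $0.6\cdot2^{-S}\ge e^{-\tau}$, the event $\cG$ holds, the original protocol is correct, and every completed polishing step yields its certificate. This probability exceeds $2e^{-3\tau}$. We may therefore fix an outcome for which, in addition, $\mathcal E_1$ and $\mathcal E_2$ hold.

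Let $\Lambda_t=(s-1)_+\Gamma$, where $s$ is the number of polishing steps completed by round $t$. The transcript is $\Lambda_t$-certified. We claim that throughout the run,
\begin{equation}\label{eq:invariant}
\ell_t\le\Lambda_t+3\Gamma,\qquad\ell_{t+1}\le\ell_t+\beta .
\end{equation}
The first inequality implies the second by $\mathcal E_1$. The first follows by induction, starting from $\ell_0\le\beta$. With $s$ steps completed, we have $\ell_t<(s+1)\Gamma$ until the next step is due or the run stops. At that moment $\ell_t\le(s+1)\Gamma+\beta$. During the $R+2$ rounds of the next step, \eqref{eq:small} gives
\[
\ell_t\le(s+1)\Gamma+(R+3)\beta<(s+2)\Gamma\le\Lambda_t+3\Gamma .
\]

The run must reach $\ell_t\ge S\Gamma$. Otherwise the original protocol ends, and $\mathcal E_1$ gives $\lambda(\spn(\hat x))<S\Gamma+\beta\le\log(1/(2\epsilon))$. This contradicts $\|\hat x-x_\star\|\le\epsilon$, because $\|x_\star\|\ge1/2$.

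\smallskip\noindent\underline{Step 2: errors are nearly null vectors.}
For $y=1,\dots,T$, let \emph{checkpoint} $y$ be the first round with $\ell_t\ge yD\beta$. Write $\ell^{(y)}$ for the value of $\ell_t$ there. By \eqref{eq:invariant},
\[
yD\beta\le\ell^{(y)}\le yD\beta+\beta\le\log(1/(2\epsilon)).
\]
Call machine $i$ \emph{current} at checkpoint $y$ if $\lambda(V_i)\ge\ell^{(y)}-4\beta$ at that round. By Proposition~\ref{prop:round}(b), at least $3m/4$ machines are current at each checkpoint. Hence at least $m/2$ machines are current at $T/2$ or more checkpoints. Fix one such machine $i$.

Let $U_y$ be the sum of its subspaces $V_i$ at checkpoints $1,\dots,y$. Put $z_y=P_{U_y}u$ and $w_y=u-z_y$. Suppose that the machine is current at $y$, and abbreviate $\ell=\ell^{(y)}$. Then
\begin{equation}\label{eq:wupper}
\|w_y\|\le e^{-\ell+4\beta}.
\end{equation}

Consider the test at this checkpoint that uses the net point of $U_y$ nearest to $z_y$. Since $0\preceq H\preceq225I$, its result satisfies
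\[
\|z^+-(I-H/225)z_y\|\le2\eta+m\eta/225\le2m\eta\le\beta e^{-\ell}.
\]
On the other hand, $\mathcal E_1$ gives $\|u-z^+\|\ge e^{-\ell-\beta}$. As $Hu=0$, we obtain
\[
(1-2\beta)^2e^{-2\ell}\le\|(I-H/225)w_y\|^2\le\|w_y\|^2-w_y^\top Hw_y/225 .
\]
Combining this with \eqref{eq:wupper} and $e^{8\beta}\le1+9\beta$ yields
\begin{equation}\label{eq:residual}
\|w_y\|^2\ge(1-4\beta)e^{-2\ell},\qquad w_y^\top Hw_y\le3000\,\beta e^{-2\ell}.
\end{equation}

\smallskip\noindent\underline{Step 3: counting the corrections.}
Let $y<y'$ be successive checkpoints at which machine $i$ is current, and let $v=z_{y'}-z_y=w_y-w_{y'}$. Then $v\in U_{y'}\cap U_y^\perp$. Hence the vectors $v$ obtained from different pairs are orthogonal, and they all lie in $U_T$.

With $\ell=\ell^{(y)}$, we have $\ell^{(y')}\ge\ell+(D-1)\beta$. By \eqref{eq:wupper}, \eqref{eq:residual}, and $2D\beta\le1$,
\begin{align*}
\|v\|^2&=\|w_y\|^2-\|w_{y'}\|^2\ge\big(1-4\beta-e^{-2(D-5)\beta}\big)e^{-2\ell}\ge(D-9)\beta e^{-2\ell},\\
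v^\top Hv&\le2w_y^\top Hw_y+2w_{y'}^\top Hw_{y'}\le12000\,\beta e^{-2\ell}.
\end{align*}
Thus $v^\top Hv\le\|v\|^2/100$, and Lemma~\ref{lem:instance}(b) gives $\|Wv\|^2\le0.09d\|v\|^2$.

There are at least $T/2-1\ge T'$ such vectors. By Lemma~\ref{lem:count}, channel $i$ has carried more than $dT/3000$ bits. By \eqref{eq:polishcost}, more than $dT/6000$ of them belong to the original protocol. This holds for at least $m/2$ machines, so the original protocol sends more than $mdT/12000$ bits. This contradiction completes the proof. \qed

\section{Consequences and Comparison}\label{sec:5}

The same instance settles the problem without strong convexity.

\begin{corollary}\label{cor:convex}
Suppose that $L/\epsilon\ge C$ and $d\ge Cm^3(L/\epsilon)^2\log^3(mL/\epsilon)$. On $\mathcal F(0,L)$, the least cost of achieving $f(\hat x)-f(x_\star)\le\epsilon$ with probability $2/3$ is $\Theta(md\sqrt{L/\epsilon})$.
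\end{corollary}

\begin{proof}
For the upper bound, apply Proposition~\ref{prop:upper} with $r=1$ and $R=\lceil\sqrt{360L/\epsilon}\,\rceil$. For the lower bound, let $\mu=2\epsilon/\epsilon_0^2$. On $\mathcal F(\mu,L)$, the required guarantee implies $\|\hat x-x_\star\|\le\epsilon_0$. Theorem~\ref{thm:main}(a) then applies with $\kappa=\epsilon_0^2L/(2\epsilon)$.
\end{proof}

Finite-sum methods are usually analyzed in terms of the smoothness of the individual functions. The next corollary treats that normalization.

\begin{corollary}\label{cor:local}
Consider instances with $\|x_\star\|\le1$ in which each $f_i$ is convex and $\hat L$-smooth and $\frac1m\sum_if_i$ is $\hat\mu$-strongly convex. Let $\hat\kappa=\hat L/\hat\mu\ge\kappa_0m$, $\epsilon\le\epsilon_0$, and $d\ge Cm\hat\kappa^2\log^3(\hat\kappa/\epsilon)$. Every protocol with accuracy $\epsilon$ on these instances costs $\Omega(d\sqrt{m\hat\kappa}\log(1/\epsilon))$ bits.
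\end{corollary}

\begin{proof}
The functions \eqref{eq:instance} are $2$-smooth, and on $\cG$ their average is $226/(m\kappa)$-strongly convex. Apply the proof of Theorem~\ref{thm:main}(a) with $\kappa=113\hat\kappa/m$.
\end{proof}

Corollary~\ref{cor:local} matches, up to logarithmic factors, the number of real coordinates exchanged by accelerated variance-reduced methods that contact one machine per iteration \cite{Katyusha}.

Table~\ref{tab:1} compares Theorem~\ref{thm:main} with earlier lower bounds. The earlier bounds contain either the factor $d$ or the factor $\sqrt\kappa$. Our result shows that the two factors multiply, and that every protocol pays their product for each machine.

\begin{table}[h]
\centering
\caption{Lower bounds for distributed strongly convex optimization, up to the normalization of $\epsilon$.}\label{tab:1}
\medskip
\begin{tabular}{lll}
\hline
Reference & Algorithms covered & Lower bound\\
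\hline
\cite{TL} & all protocols, $m=2$ & $d\log(1/\epsilon)$ bits\\
\cite{KA} & all protocols & $md\log(1/\epsilon)$ bits\\
\cite{AS,Scaman} & span-restricted methods & $\sqrt\kappa\log(1/\epsilon)$ rounds\\
Theorem~\ref{thm:main} & all protocols & $md\sqrt\kappa\log(1/\epsilon)$ bits (tight)\\
\hline
\end{tabular}
\end{table}

\section{Conclusion}\label{sec:6}

Accelerated methods under the growth condition trade shorter messages for more iterations and leave the total communication unchanged. We have shown that this total is a property of the optimization problem. In high dimension, the bit complexity of distributed smooth strongly convex minimization is $\Theta(md\sqrt\kappa\log(1/\epsilon))$, and it is attained by accelerated dual averaging with a constant number of bits per coordinate.

The result has three limitations. First, it requires \eqref{eq:dim}. Some lower bound on $d$ is necessary, because in small dimension the machines can transmit their quadratic functions with about $d^2$ numbers each. We have not determined the complexity in the intermediate range. Second, the factor $m$ counts bits in both directions on private channels, and we do not prove it for a shared broadcast channel or for the uplink alone. Third, the constants are far from sharp.

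\appendix

\section{Proofs of Section \ref{sec:2}}\label{app:upper}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By scaling, let $L=1$. Write $\Delta_f(x,y)=f(x)-f(y)-\nabla f(y)^\top(x-y)$. We have $\sum_i\Delta_{f_i}=\Delta_f$ with nonnegative terms, so each $f_i$ is $1$-smooth. The standard co-coercivity inequality \cite{Nesterov} gives
\begin{equation}\label{eq:coco}
\sum_i\|\nabla f_i(x)-\nabla f_i(y)\|^2\le2\Delta_f(x,y),\qquad\|\nabla f(x)-\nabla f(y)\|^2\le2\Delta_f(x,y).
\end{equation}
Define
\[
\Delta_t=\E\Delta_f(x_{t-1},x_t),\qquad E_t=\sum_i\E\|h_{i,t}-\nabla f_i(x_t)\|^2,\qquad F_t=\E\|g_t-\nabla f(x_t)\|^2 .
\]
Put $Y_t=E_t+F_t$. Then $Y_0\le2r^2$. Also $\Delta_1=0$, because $x_1=p$.

We first bound the noise. The rounding errors are unbiased and conditionally independent. By \eqref{eq:Q} and \eqref{eq:coco},
\begin{gather*}
E_t\le\tfrac1{64}(4\Delta_t+2E_{t-1})+m\rho^2,\qquad F_t\le E_t+\tfrac1{64}(E_t+4\Delta_t+2F_{t-1})+\rho^2,\\
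\E\|g_t-g_{t-1}\|^2\le F_t+4\Delta_t+2F_{t-1}.
\end{gather*}
The first line implies $Y_t\le Y_{t-1}/8+\Delta_t+4m\rho^2$. Let $\Sigma=\sum_{t\le R}t^2Y_t$ and $\Delta=\sum_{t\le R}t^2\Delta_t$. Since $\sum_{t\le R}t^2Y_{t-1}\le Y_0+4\Sigma$ and $m\rho^2R^3=r^2$, we obtain
\begin{equation}\label{eq:noise}
\Sigma\le8.5r^2+2\Delta,\qquad\sum_{t\le R}t^2\,\E\|g_t-g_{t-1}\|^2\le9\Sigma+4\Delta+4r^2\le81r^2+22\Delta .
\end{equation}

We next bound the objective. Let $a_t=t(t+1)/2$. Since $a_{t-1}(x_t-x_{t-1})=t(z_t-x_t)$, convexity gives
\[
a_t(f(x_t)-f(x_\star))-a_{t-1}(f(x_{t-1})-f(x_\star))\le t\,\nabla f(x_t)^\top(z_t-x_\star)-a_{t-1}\Delta_f(x_{t-1},x_t).
\]
Let $y_t=p-\frac1{88}\sum_{l\le t}l\,g_l$, so that $z_t=y_{t-1}-t\,g_{t-1}/88$. Expanding the squares shows that
\[
t\,g_t^\top(z_t-x_\star)\le44\big(\|y_{t-1}-x_\star\|^2-\|y_t-x_\star\|^2\big)+\frac{t^2}{176}\|g_t-g_{t-1}\|^2 .
\]
The vector $g_t$ is conditionally unbiased for $\nabla f(x_t)$, and $a_{t-1}\ge t^2/4$ for $t\ge2$. Summing over $t$ and using \eqref{eq:noise}, we get
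\[
a_R\,\E[f(x_R)-f(x_\star)]+\frac\Delta4\le44r^2+\frac{81r^2+22\Delta}{176}\le45r^2+\frac\Delta8 .
\]
This proves the first bound. It also gives $\Delta\le360r^2$, and hence $R^2E_R\le\Sigma\le729r^2$.

Finally, the expected squared norms of all arguments of $Q$ sum to at most $8\Delta+3\Sigma+2Y_0\le Cr^2$. By Markov's inequality, some argument exceeds $2^d\rho$ in norm with probability at most $Cr^2/(4^d\rho^2)=CmR^34^{-d}$.
\end{proof}

\section{Proofs of Section \ref{sec:3}}\label{app:instance}

\begin{proof}[Proof of Lemma~\ref{lem:instance}]
(a) Under $\omega$, the density of $u_1$ at $t$ is at least $\frac12(1-t^2)^{d/2}$. The interval $[\sqrt\gamma,1.2\sqrt\gamma]$ therefore has probability at least $0.1\sqrt\gamma\,e^{-0.75b}$. This is at least $e^{-b}$ by \eqref{eq:dim}.

(b) Condition on $u$, and write $e_1=u_1u+\sqrt{1-u_1^2}\,h$ for a unit vector $h\perp u$. Regard $W$ and the $A_i$ as standard Gaussian matrices on $u^\perp$. Let $\cG$ be the event that
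\[
\|W\|\le3\sqrt d,\qquad\min_i\sigma_{\min}(A_i^\top)\ge\frac{\sqrt d}5,\qquad\sigma_{\min}(W)\ge\frac{\gamma\sqrt d}4,\qquad h^\top(W^\top W)^{-1}h\le\frac2b .
\]
We have $n\le0.505d$ and $\sqrt N-\sqrt d\ge0.49\gamma\sqrt d$. The reciprocal of the last quadratic form has the law $\chi^2_{b+2}$. Lemma~\ref{lem:gauss}(a),(c) and \eqref{eq:dim} thus give $\PP(\cG)\ge0.9$.

On $\cG$, we have $A_i^\top A_i/(9d)\preceq I-P_{K_i}\preceq25A_i^\top A_i/d$. Summing over $i$ proves the bounds on $H$. In particular, $\nabla^2f=H+e_1e_1^\top\preceq226I$.

Write $x=tu+z$ with $z\perp u$. Then $\|Wz\|^2\le9d\,x^\top Hx$, so
\[
\|z\|^2\le\frac{144}{\gamma^2}\,x^\top Hx,\qquad(h^\top z)^2\le\frac{18}\gamma\,x^\top Hx .
\]
Moreover, $\sqrt\gamma\,|t|\le|x_1|+|h^\top z|$, which gives $t^2\le36\gamma^{-2}(x_1^2+x^\top Hx)$. Adding the bounds shows that $\|x\|^2\le180\gamma^{-2}x^\top\nabla^2f\,x$. Finally, $\gamma^2/180\ge226/\kappa=\mu$ and $\sum_i\|\nabla f_i(0)\|^2=\gamma/m\le L^2$.

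(c) Now let $W$ be a standard Gaussian $N\times d$ matrix with blocks $A_i$, and let $K_i=\ker A_i$. The event $\max_i\|A_i\|\le3\sqrt d$ has probability at least $1/2$. It is independent of the kernels by rotation invariance, and on it $W^\top W\preceq9dH$. By Lemma~\ref{lem:gauss}(b), the probability in question is at most
\[
2\,\PP\Big(\sigma_{\min}(W)\le\frac{\gamma\sqrt d\,e^{-\Lambda}}3\Big)\le2\Big(\frac{e\sqrt{Nd}\,\gamma e^{-\Lambda}}{3(b+1)}\Big)^{b+1}\le2e^{-b\Lambda}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{QSGD} Alistarh D, Grubic D, Li J, Tomioka R, Vojnovic M (2017) QSGD: Communication-efficient SGD via gradient quantization and encoding. \emph{Advances in Neural Information Processing Systems}.
\bibitem{Katyusha} Allen-Zhu Z (2018) Katyusha: The first direct acceleration of stochastic gradient methods. \emph{Journal of Machine Learning Research} 18.
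\bibitem{AS} Arjevani Y, Shamir O (2015) Communication complexity of distributed convex learning and optimization. \emph{Advances in Neural Information Processing Systems}.
\bibitem{BHSW} Braverman M, Hazan E, Simchowitz M, Woodworth B (2020) The gradient complexity of linear regression. \emph{Conference on Learning Theory}.
\bibitem{BS} Busemann H, Straus EG (1960) Area and normality. \emph{Pacific Journal of Mathematics} 10.
\bibitem{CNK} Chen YL, Na S, Kolar M (2020) Convergence analysis of accelerated stochastic gradient descent under the growth condition. arXiv:2006.06782.
\bibitem{DKS} Dagan Y, Kur G, Shamir O (2019) Space lower bounds for linear prediction in the streaming model. \emph{Conference on Learning Theory}.
\bibitem{DS} Davidson KR, Szarek SJ (2001) Local operator theory, random matrices and Banach spaces. \emph{Handbook of the Geometry of Banach Spaces}, volume 1 (North-Holland).
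\bibitem{DEM} Derezi\'nski M, Epperly EN, Meyer RA (2026) The matrix-vector complexity of $Ax=b$. arXiv:2602.04842.
\bibitem{Ghadiri} Ghadiri M, Lee YT, Padmanabhan S, Swartworth W, Woodruff DP, Ye G (2024) Improving the bit complexity of communication for distributed convex optimization. \emph{ACM Symposium on Theory of Computing}.
\bibitem{Grinberg} Grinberg EL (1991) Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies. \emph{Mathematische Annalen} 291.
\bibitem{HMT} Halko N, Martinsson PG, Tropp JA (2011) Finding structure with randomness: Probabilistic algorithms for constructing approximate matrix decompositions. \emph{SIAM Review} 53(2).
\bibitem{HHY} He Y, Huang X, Yuan K (2023) Unbiased compression saves communication in distributed optimization: When and how much? \emph{Advances in Neural Information Processing Systems}.
\bibitem{Joulani} Joulani P, Raj A, Gy\"orgy A, Szepesv\'ari C (2020) A simpler approach to accelerated optimization: Iterative averaging meets optimism. \emph{International Conference on Machine Learning}.
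\bibitem{KA} Korhonen JH, Alistarh D (2021) Towards tight communication lower bounds for distributed optimisation. \emph{Advances in Neural Information Processing Systems}.
\bibitem{KN} Kushilevitz E, Nisan N (1997) \emph{Communication Complexity} (Cambridge University Press).
\bibitem{ADIANA} Li Z, Kovalev D, Qian X, Richt\'arik P (2020) Acceleration for compressed gradient descent in distributed and federated optimization. \emph{International Conference on Machine Learning}.
\bibitem{CANITA} Li Z, Richt\'arik P (2021) CANITA: Faster rates for distributed convex optimization with communication compression. \emph{Advances in Neural Information Processing Systems}.
\bibitem{DIANA} Mishchenko K, Gorbunov E, Tak\'a\v{c} M, Richt\'arik P (2019) Distributed learning with compressed gradient differences. arXiv:1901.09269.
\bibitem{Muirhead} Muirhead RJ (1982) \emph{Aspects of Multivariate Statistical Theory} (Wiley).
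\bibitem{Nesterov} Nesterov Y (2004) \emph{Introductory Lectures on Convex Optimization} (Springer).
\bibitem{Scaman} Scaman K, Bach F, Bubeck S, Lee YT, Massouli\'e L (2017) Optimal algorithms for smooth and strongly convex distributed optimization in networks. \emph{International Conference on Machine Learning}.
\bibitem{Shamir} Shamir O (2026) A simple complexity lower bound for solving $Ax=b$. arXiv:2609.10874.
\bibitem{SSV} Sharan V, Sidford A, Valiant G (2019) Memory-sample tradeoffs for linear regression with small error. \emph{ACM Symposium on Theory of Computing}.
\bibitem{SER} Simchowitz M, El Alaoui A, Recht B (2018) Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. \emph{ACM Symposium on Theory of Computing}.
\bibitem{TL} Tsitsiklis JN, Luo ZQ (1987) Communication complexity of convex optimization. \emph{Journal of Complexity} 3(3).
\bibitem{VBS} Vaswani S, Bach F, Schmidt M (2019) Fast and faster convergence of SGD for over-parameterized models and an accelerated perceptron. \emph{International Conference on Artificial Intelligence and Statistics}.
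\bibitem{VWW} Vempala SS, Wang R, Woodruff DP (2020) The communication complexity of optimization. \emph{ACM-SIAM Symposium on Discrete Algorithms}.
\end{thebibliography}

\end{document}
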